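\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\nnorm}[1]{\lvert\!|\!| #1|\!|\!\rvert}

\begin{document}

\title[Multiplicative actions without nilsequences]{Decomposition and recurrence for multiplicative actions without nilsequences}
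\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis proved convergence and multiple recurrence theorems for finitely generated multiplicative actions along linear forms in two variables and along products of such forms. His proofs depend on the inverse theorem for the Gowers norms and on equidistribution on nilmanifolds. We prove the same theorems, and the decomposition results behind them, using neither. The new ingredient is a short degree lowering argument for sequences with multiplicative structure, which needs only Parseval's identity and the Cauchy--Schwarz and Tur\'an--Kubilius inequalities. It also gives an elementary proof that aperiodic completely multiplicative functions are Gowers uniform of every order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\CX,\mu)$ be a Lebesgue probability space. A \emph{multiplicative action} on it is a homomorphism $r\mapsto T_r$ from the multiplicative group of positive rationals to the invertible measure preserving transformations of $X$. It is \emph{finitely generated} if $T_p$ takes finitely many values as $p$ runs over the primes. The standard example is $T_n=T^{\Omega(n)}$, where $\Omega(n)$ counts prime factors with multiplicity; see Bergelson and Richter \cite{BR}.

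Recurrence properties of these actions encode density regularity of homogeneous equations. With this application in view, Frantzikinakis \cite{Fr} studied averages such as
\[
\E_{m,n\in[N]}\,T_mF_0\cdot T_{m+n}F_1\cdots T_{m+\ell n}F_\ell
\quad\text{and}\quad
\E_{m,n\in[N]}\,T_{(m+n)(m+2n)}F_1\cdot T_{mn}F_2 .
\]
For finitely generated actions he proved mean convergence and optimal lower bounds for the associated intersections. He splits each function into a pretentious and an aperiodic part, and the hard step is to show that the aperiodic part is negligible. For this he adapts the proof of the theorem of Frantzikinakis and Host \cite[Theorem~2.5]{FH17} that aperiodic multiplicative functions are Gowers uniform. That proof starts from the inverse theorem of Green, Tao and Ziegler \cite{GTZ}, applies the criterion of Daboussi and K\'atai \cite{DD,Ka}, and continues with a long analysis of orbits on nilmanifolds based on \cite{GT12a}.

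We replace this whole chain by the elementary argument of Section~\ref{S:inverse}. To our knowledge, all earlier proofs of uniformity of every order go through nilsequences, even for the Liouville function (see \cite{GT12b,GTZ}). The only substantial result that we quote is Hal\'asz's mean value theorem, which concerns averages of a single multiplicative function and is also used in \cite{Fr}.

Theorems \ref{T:A}--\ref{T:dec} below are due to Frantzikinakis, and our contribution is their proof. Outside Section~\ref{S:inverse} we follow the outline of \cite{Fr}, with some shortcuts, but we assume no result of \cite{Fr} or \cite{FH17}.

\subsection*{Related work}
Degree lowering is a strategy introduced by Peluse \cite{Pe} and Peluse and Prendiville \cite{PP} for polynomial progressions. The principle that the frequencies of derivatives satisfy additive relations goes back to Gowers \cite{Go}, and Lemma~\ref{L:cube} is an instance of it. Comparing a correlation with its restriction to the multiples of a prime is central to \cite{DD,Ka,Ta}, and it is used to relate frequencies in \cite{MRT}. Proposition~\ref{P:major} is close in spirit to the absence of irrational spectrum in Furstenberg systems of multiplicative functions \cite{FH18}. More recently, Charamaras, Koutsogiannis and Tsinas \cite{CKT} settled a problem from \cite{Fr} on one-variable averages for commuting actions, using box seminorms and magic extensions. Their averages are different from ours.

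\subsection*{Notation and conventions}
We write $[N]=\{1,\dots,N\}$, $\Z_+=\{0,1,\dots\}$ and $e(\xi)=e^{2\pi i\xi}$. The closed unit disc is $\U$, complex conjugation is $\CC$, and $\|\xi\|_\T$ is the distance from $\xi$ to $\Z$. The symbol $\E_{n\in S}$ denotes the average over a finite set $S$. We put $T_rF=F\circ T_r$, and $\|\cdot\|_2$ is the norm of $L^2(\mu)$. For a set $S$ of primes, $\rho(S)=\sum_{p\in S}1/p$. We also use
\[
\Phi_K=\Big\{\prod_{p\le K}p^{a_p}\colon K<a_p\le 2K\Big\},\qquad Q_K=\max\Phi_K,\qquad S_{\delta,N}=\N\cap(e^{-\delta}N,N].
\]

A \emph{grid} is a product of two infinite arithmetic progressions in $\Z$. By \emph{regions} $\Omega_N$ we mean the intersections of one fixed grid with convex subsets of $[1,N]^2$.

Unless we say otherwise, a \emph{linear form} is a non-zero function $L(z)=\alpha m+\beta n$ of $z=(m,n)$ with $\alpha,\beta\in\Z_+$. Two forms are \emph{independent} if they are not proportional. A \emph{rational polynomial} (that factors linearly) is a product $R=c\prod_jL_j^{k_j}$, where $c>0$ is rational, $k_j\in\Z$, and the forms $L_j$ are pairwise independent. Its \emph{factors} are the $L_j$ with $k_j\ne0$, and $\deg R=\sum_jk_j$. It is \emph{primitive} if $\gcd_jk_j=1$, that is, if it is not a constant times an $r$-th power with $r\ge2$. A point is a \emph{simple zero} of $R$ if exactly one factor vanishes there and this factor has exponent $1$.

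\section{Main results}

\subsection{Multiple recurrence and convergence}
Different actions are never assumed to commute. An action is \emph{aperiodic} if $\E_{n\in[N]}T_{qn+r}F\to\int F\,d\mu$ in $L^2(\mu)$ for all $F\in L^2(\mu)$, $q\in\N$, $r\in\Z_+$. The lower density of $E\subset\N^2$ is $\liminf_N|E\cap[N]^2|/N^2$.

\begin{theorem}[{\cite[Theorem 2.1]{Fr}}]\label{T:A}
Consider finitely generated actions $T_{1,n},\dots,T_{\ell,n}$ on $(X,\CX,\mu)$ and pairwise independent linear forms $L_1,\dots,L_\ell$.
\begin{enumerate}[(i)]
\item If $\Lambda$ is a grid and $F_1,\dots,F_\ell\in L^\infty(\mu)$, then
\[
\E_{z\in[N]^2}\,\one_\Lambda(z)\prod_{j=1}^\ell T_{j,L_j(z)}F_j
\]
has a limit in $L^2(\mu)$. When $\Lambda=\Z^2$ and every action is aperiodic, the limit is $\prod_j\int F_j\,d\mu$.
\item Assume that some $z_0\in\Z^2$ has $L_1(z_0)\in\{0,1\}$ and $L_j(z_0)=1$ for $j\ge2$. If $A\in\CX$ and $\eps>0$, then
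\[
\mu\Big(A\cap\bigcap_{j=1}^\ell T_{j,L_j(z)}^{-1}A\Big)\ge\mu(A)^{\ell+1}-\eps
\]
for a set of $z\in\N^2$ of positive lower density.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.2]{Fr}}]\label{T:B}
Consider finitely generated actions $T_{1,n},T_{2,n}$ on $(X,\CX,\mu)$. Let $R_2=cL_1^kL_2^l$ be a rational polynomial with $L_1,L_2$ independent and $\gcd(k,l)=1$. Let $R_1$ be a rational polynomial that cannot be written as $c'L_1^{k'}L_2^{l'}R^r$ with $R$ a rational polynomial and $r\ge2$.
\begin{enumerate}[(i)]
\item If $\Lambda$ is a grid and $F_1,F_2\in L^\infty(\mu)$, then $\E_{z\in[N]^2}\one_\Lambda(z)\,T_{1,R_1(z)}F_1\cdot T_{2,R_2(z)}F_2$ has a limit in $L^2(\mu)$.
\item Assume that some $z_0\in\Z_+^2$ has $R_2(z_0)=1$, and that $z_0$ satisfies $R_1(z_0)=1$ or is a simple zero of $R_1$. If $A\in\CX$ and $\eps>0$, then
\[
\mu\big(A\cap T_{1,R_1(z)}^{-1}A\cap T_{2,R_2(z)}^{-1}A\big)\ge\mu(A)^3-\eps
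\]
for a set of $z\in\N^2$ of positive lower density.
\item When $\deg R_1=0$ and $R_1(z_0)=R_2(z_0)=1$ for some $z_0\in\Z_+^2$, the conclusion of (ii) does not require $T_{1,n}$ to be finitely generated.
\end{enumerate}
\end{theorem}

\subsection{Decomposition results}
For $h\in\Z^s$ and a function $g$ on $\Z$ we put
\[
\Delta_hg(n)=\prod_{\omega\in\{0,1\}^s}\CC^{|\omega|}g(n+\omega\cdot h),
\]
with $\Delta_hg=g$ when $s=0$. The \emph{mixed seminorms} of \cite{Fr} are given by
\[
\nnorm F_{U^s}^{2^s}=\limsup_{N\to\infty}\int\E_{n\in[N],\,h\in[N]^s}\,\Delta_ha_{x,N}(n)\,d\mu(x),
\]
where $a_{x,N}$ is the $N$-periodic extension of $(F(T_nx))_{n\in[N]}$. The pretentious factor $\CX_p$ is defined in Section~\ref{S:dec}.

\begin{theorem}[{\cite[Theorems 2.3 and 2.4]{Fr}}]\label{T:dec}
Given a multiplicative action and $F\in L^\infty(\mu)$, put $F_p=\E(F|\CX_p)$ and $F_a=F-F_p$. Let $b\in\N$.
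\begin{enumerate}[(i)]
\item We have
\[
\lim_{\delta\to0^+}\limsup_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{n\in S_{\delta,N}}\big\|T_{Qn+b}F_p-\E_{n'\in S_{\delta,N}}T_{Qn'+b}F_p\big\|_2=0.
\]
\item If $R$ is a primitive rational polynomial, then $\E_{z\in[N]^2}T_{R(z)}F_a\to0$ in $L^2(\mu)$.
\end{enumerate}
If the action is finitely generated, then in addition:
\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item $\lim_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{n\in[N]}\|T_{Qn+b}F_p-T_bF_p\|_2=0$.
\item $\nnorm{F_a}_{U^s}=0$ for all $s\in\N$.
\end{enumerate}
\end{theorem}

\subsection{Sequences with multiplicative structure}
For $a\colon\N\to\U$ let $g=a\one_{[N]}$, regarded as a function on $\Z$, and put
\[
U_s(a;N)=N^{-s-1}\sum_{n\in\Z,\,h\in\Z^s}\Delta_hg(n).
\]
Up to normalization this is the $2^s$-th power of the Gowers norm of $g$. Let $P$ be a set of primes. We call $a$ \emph{$P$-structured} if there are $b\colon\N\to\U$ and $c_p\in\U$ with
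\[
a(pn)=c_p\,b(n)\qquad(p\in P,\ n\in\N).
\]
Completely multiplicative functions are $P$-structured for every $P$. So are the sequences $F(T_nx)$ with $|F|\le1$, provided that $T_p$ is the same for all $p\in P$. The next result is our substitute for \cite[Theorem~2.5]{FH17} and its adaptation in \cite[Section~6]{Fr}.

\begin{theorem}\label{T:inv}
Let $\rho(P)=\infty$, $s\ge2$ and $\delta>0$. There are $q,N_0\in\N$ and $\eta>0$ with the following property. If $N\ge N_0$ and $a$ is $P$-structured with $U_s(a;N)\ge\delta$, then for some $i,r\in[q]$,
\[
\Big|\sum_{n\le iN/q,\ n\equiv r\,(\mathrm{mod}\ q)}a(n)\Big|\ge\eta N.
\]
\end{theorem}

\section{Proof strategy and main ideas}

We sketch the proof of Theorem~\ref{T:inv} for the Liouville function $\lambda$. If $U_{s+2}(\lambda;N)$ is large, then many derivatives $\Delta_h\lambda$, $h\in\Z^s$, have a large Fourier coefficient. We can arrange that this happens at $h=pw$, for one $w$ and many primes $p$. Call the frequency $\alpha_p$. We compute it in two ways.

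First, by the Tur\'an--Kubilius inequality, the correlation with $e(n\alpha_p)$ usually survives when $n$ is restricted to the multiples of $p$. There $\Delta_{pw}\lambda(pm)=\pm\Delta_w\lambda(m)$, so $p\alpha_p$ is a large frequency of the single function $\Delta_w\lambda$. This function has few large frequencies. Hence $p\alpha_p\approx\theta$ for one $\theta$ and many $p$.

Second, $\Delta_{pw}\lambda(n)$ is a product of functions of linear forms in $(n,p)$. The Cauchy--Schwarz inequality removes these functions and shows that the alternating sum of the $\alpha_p$ vanishes, approximately, on some cube of primes.

Thus $\alpha_p$ behaves both like $\theta/p$ and like a polynomial in $p$. But the alternating sum of $1/p$ over a non-degenerate cube of primes is never zero. It follows that $\theta$, and with it $\alpha_p$, is close to a rational with bounded denominator. So there are essentially boundedly many frequencies, and one of them serves for many $h$. This says that $U_{s+1}(\lambda;N)$ is large, and we iterate.

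Theorem~\ref{T:inv} removes the aperiodic parts from our averages. The pretentious parts are nearly periodic, which gives convergence, and nearly constant on suitable grids, which gives recurrence.

\section{Background and preliminary results}

\subsection{Two elementary inequalities}
Let $\phi,\phi_1,\dots,\phi_\ell\colon[H]^\ell\to\U$, where $\phi_j$ does not depend on the $j$-th coordinate. Applying the Cauchy--Schwarz inequality once in each coordinate gives the box inequality (see \cite[Appendix~B]{GT10})
\begin{equation}\label{E:box}
\Big|\E_{k\in[H]^\ell}\,\phi(k)\prod_{j=1}^\ell\phi_j(k)\Big|^{2^\ell}\le\E_{k^0,k^1\in[H]^\ell}\prod_{\omega\in\{0,1\}^\ell}\CC^{|\omega|}\phi(k^\omega),
\end{equation}
where $k^\omega=(k_1^{\omega_1},\dots,k_\ell^{\omega_\ell})$.

Next let $\CP$ be a finite set of primes with product $D$, let $N\ge D$, and let $G\colon\Z\to\U$ be supported on $[N]$. We use the Tur\'an--Kubilius inequality in the dual form
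\begin{equation}\label{E:TK}
\sum_{p\in\CP}\frac1p\,\Big|\frac1N\sum_nG(n)-\frac pN\sum_mG(pm)\Big|^2\le2.
\end{equation}
To see this, take a multiple $N'$ of $D$ in $[N,2N]$. The functions $p\one_{p\mid n}-1$ are orthogonal in $\ell^2([N'])$, with squared norms $(p-1)N'$. Now apply Bessel's inequality.

\subsection{Pretentious and aperiodic multiplicative functions}
Let $\CM$ be the compact group of completely multiplicative functions of modulus one. We identify it with the dual of the group of positive rationals. A function $f\in\CM$ is \emph{aperiodic} if $\E_{n\in[N]}f(qn+r)\to0$ for all $q\in\N$, $r\in\Z_+$, and \emph{pretentious} otherwise. The corresponding sets $\CM_a$ and $\CM_p$ are Borel. Hal\'asz's theorem \cite{Ha}, in the form given by Daboussi and Delange \cite{DD}, states that $f$ is pretentious if and only if
\begin{equation}\label{E:pret}
\sum_p\frac{|f(p)-\chi(p)p^{it}|^2}{p}<\infty
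\end{equation}
for some Dirichlet character $\chi$ and $t\in\R$. In particular, $\CM_p$ is a group.

The next two lemmas are versions of \cite[Lemma~2.5]{KMPT} and of results in \cite[Appendix~B]{Cha}. We include their proofs.

\begin{lemma}\label{L:conc}
If $f\in\CM$ satisfies \eqref{E:pret}, then there are numbers $\gamma_{K,N}$ of modulus one such that, for every $b\in\N$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{n\in[N]}\big|f(Qn+b)-f(b)(Qn/b)^{it}\gamma_{K,N}\big|=0.
\]
\end{lemma}

\begin{proof}
For large $p$ write $f(p)=\chi(p)p^{it}e^{i\theta_p}$ with $|\theta_p|\le\pi$, so that $\sum_p\theta_p^2/p<\infty$. Let $K$ be large. Then $Q'=Q/b$ is an integer, divisible by the modulus of $\chi$, whose prime factors are exactly the primes $p\le K$. Put $m=Q'n+1$. The proportion of $n\in[N]$ for which $m$ is not squarefree is at most $1/K+o(1)$ as $N\to\infty$. For all other $n$,
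\[
f(Qn+b)=f(b)\,m^{it}\exp\Big(i\sum_{p\mid m}\theta_p\Big),
\]
and $m^{it}-(Q'n)^{it}\to0$ as $n\to\infty$. The primes $p>N^{1/3}$ contribute to the last sum, in mean, at most
\[
\sum_{N^{1/3}<p\le Q'N+1}|\theta_p|\Big(\frac1p+\frac1N\Big)=o(1).
\]
Here we used the Cauchy--Schwarz inequality, Mertens' estimate, and the fact that the primes have density zero. For the remaining primes, expanding the square gives
\[
\E_{n\in[N]}\Big|\sum_{K<p\le N^{1/3}}\theta_p\Big(\one_{p\mid m}-\frac1p\Big)\Big|^2\le\sum_{p>K}\frac{\theta_p^2}p+O(N^{-1/3}).
\]
So we may take $\gamma_{K,N}=\exp\big(i\sum_{K<p\le N^{1/3}}\theta_p/p\big)$.
\end{proof}

\begin{lemma}\label{L:fg}
Suppose that $f\in\CM_p$ takes finitely many values at the primes. Then Lemma~\ref{L:conc} holds with $t=0$ and $\gamma_{K,N}=1$. Moreover, for large $K$ there are sets $E_K\subset\N$ such that $\sup_N|E_K\cap[N]|/N\to0$ as $K\to\infty$, and
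\[
f(n)=f(n')\quad\text{whenever } n\equiv n'\ (\mathrm{mod}\ Q_K)\text{ and }n,n'\notin E_K.
\]
\end{lemma}

\begin{proof}
At large primes $f\overline\chi$ takes finitely many values on the unit circle. Hence there is $j\in\N$ for which the $j$-th powers of all these values have real part at least $1/2$. By \eqref{E:pret}, $\Re(p^{ijt})\ge1/4$ outside a set of primes with finite reciprocal sum. Therefore
\[
\log|\zeta(\sigma+ijt)|=\sum_p\Re(p^{-ijt})p^{-\sigma}+O(1)\to\infty\qquad(\sigma\to1^+),
\]
which forces $t=0$. Now \eqref{E:pret} shows that $S=\{p\colon f(p)\neq\chi(p)\}$ has $\rho(S)<\infty$. Since $\theta_p=0$ outside $S$, we have $\sup_N|\gamma_{K,N}-1|\to0$.

Let $E_K$ consist of the multiples of the primes $p>K$ in $S$ and the multiples of $p^K$, $p\le K$. The density bound is clear. If $n,n'\notin E_K$ are congruent modulo $Q_K$, then they have the same largest divisor $n_0$ composed of primes $p\le K$. For large $K$ the quotients $n/n_0$ and $n'/n_0$ are congruent modulo the modulus of $\chi$, and $f$ agrees with $\chi$ on both.
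\end{proof}

\subsection{Spectral theory and ergodic facts}
The spectral theorem attaches to an action and a function $F\in L^2(\mu)$ a finite measure $\sigma_F$ on $\CM$ with
\begin{equation}\label{E:spec}
\langle T_rF,T_{r'}F\rangle=\int f(r)\overline{f(r')}\,d\sigma_F(f).
\end{equation}
Thus $\|\sum_rc_rT_rF\|_2=\|\sum_rc_rf(r)\|_{L^2(\sigma_F)}$ for finite sums. Combined with Fatou's lemma, applied once for each limit, this turns a mean estimate that holds for $\sigma_F$-almost every $f$ into the corresponding estimate for $F$ in $L^2(\mu)$. We call this step \emph{spectral transfer}. If $T_p=T_{p'}$, then $f(p)=f(p')$ for $\sigma_F$-almost every $f$. So for a finitely generated action almost every $f$ takes finitely many values at the primes.

Let $\CI$ be the $\sigma$-algebra of invariant sets. Since $(\Phi_K)$ is a multiplicative F\o lner sequence, the mean ergodic theorem gives
\begin{equation}\label{E:met}
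\E_{Q\in\Phi_K}T_QF\to\E(F|\CI)\quad\text{in }L^2(\mu).
\end{equation}
Finally, Chu's inequality \cite[Lemma~1.6]{Chu}, a consequence of H\"older's inequality, states that for bounded $F\ge0$ and arbitrary sub-$\sigma$-algebras $\CX_1,\dots,\CX_\ell$,
\begin{equation}\label{E:chu}
\int F\prod_{j=1}^\ell\E(F|\CX_j)\,d\mu\ge\Big(\int F\,d\mu\Big)^{\ell+1}.
\end{equation}

\section{Decomposition results for multiplicative actions}\label{S:dec}

Here we prove parts (i) and (iii) of Theorem~\ref{T:dec}. The other two parts are proved in Section~\ref{SS:vanish}. Let $\Pi$ be the spectral projection of $L^2(\mu)$ associated with the Borel set $\CM_p$. Its range $X_p$ consists of the functions $F$ with $\sigma_F(\CM_a)=0$, and its kernel $X_a$ of those with $\sigma_F(\CM_p)=0$.

\begin{proposition}\label{P:factor}
We have $\Pi=\E(\,\cdot\,|\CX_p)$ for an invariant $\sigma$-algebra $\CX_p\supset\CI$, and Theorem~\ref{T:dec}(i) holds. A function $F$ lies in $X_a$ if and only if $\|\E_{n\in[N]}T_{qn+r}F\|_2\to0$ for all $q\in\N$, $r\in\Z_+$.
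\end{proposition}

\begin{proof}
For $f$ as in \eqref{E:pret}, Lemma~\ref{L:conc} gives
\begin{equation}\label{E:short}
\limsup_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{n,n'\in S_{\delta,N}}|f(Qn+b)-f(Qn'+b)|\le|t|\delta .
\end{equation}
By spectral transfer, $\Pi F$ has the property in Theorem~\ref{T:dec}(i).

Let $V=\E_{n\in S_{\delta,N}}T_{Q_Kn+1}$. The operator $V^*V$ has spectral multiplier $|\E_{n\in S_{\delta,N}}f(Q_Kn+1)|^2$. For $f\in\CM_a$ this tends to $0$ as $N\to\infty$. For $f\in\CM_p$ it approaches $1$ by \eqref{E:short}. Hence
\begin{equation}\label{E:markov}
\lim_{\delta\to0^+}\limsup_{K\to\infty}\limsup_{N\to\infty}\|V^*VF-\Pi F\|_2=0\qquad(F\in L^2(\mu)).
\end{equation}
So $\Pi$ fixes the constants and preserves non-negativity. An orthogonal projection with these two properties is a conditional expectation \cite[Section~13.3]{EFHN}. The $\sigma$-algebra is invariant because $\Pi$ commutes with the action, and it contains $\CI$ because the function $f=1$ is pretentious.

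In the last assertion, the forward implication follows by spectral transfer. Conversely, if all these means vanish, then $VF\to0$ as $N\to\infty$, and \eqref{E:markov} gives $\Pi F=0$.
\end{proof}

For $z\in\N^2$ let $z^{(K)}$ be the point of $[Q_K]^2$ congruent to $z$ modulo $Q_K$.

\begin{proposition}\label{P:conc}
Let $F\in X_p$, let $R$ be a rational polynomial, and let $z_0\in\Z^2$ be a point at which all factors of $R$ are positive. If the action is finitely generated, then
\begin{gather}
\lim_{K\to\infty}\limsup_{N\to\infty}\E_{z\in[N]^2}\|T_{R(z)}F-T_{R(z^{(K)})}F\|_2=0,\label{E:per}\\
\lim_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{z\in[N]^2}\|T_{R(Qz+z_0)}F-T_{R(z_0)}F\|_2=0.\label{E:conc}
\end{gather}
For an arbitrary action, suppose that $\deg R=0$ and $R(z_0)=1$, and that $\Gamma_\delta\subset(0,\infty)^2$, $\delta>0$, are non-empty open convex cones on which $|\log R|\le\delta$. Then
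\begin{equation}\label{E:cone}
\lim_{\delta\to0^+}\limsup_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{z\in\Gamma_\delta\cap[N]^2}\|T_{R(Qz+z_0)}F-F\|_2=0.
\end{equation}
\end{proposition}

\begin{proof}
By spectral transfer it is enough to prove the analogous statements for a single $f\in\CM_p$. In the first two cases we may assume that Lemma~\ref{L:fg} applies to $f$. Choose $B\in\N$ so that every factor $L$ of $R$ maps $[N]^2$ into $[BN]$. Each value is taken at most $N$ times, so
\begin{equation}\label{E:2D}
\E_{z\in[N]^2}\phi(L(z))\le B\,\E_{n\in[BN]}\phi(n)\qquad\text{for }\phi\ge0.
\end{equation}

We have $f(R(z))=f(R(z^{(K)}))$ unless $L(z)$ or $L(z^{(K)})$ lies in $E_K$ for some factor $L$. By \eqref{E:2D}, used once with $N$ and once with $Q_K$, the upper density of such $z$ tends to $0$ as $K\to\infty$. This proves \eqref{E:per}.

Next apply Lemma~\ref{L:conc} with $b=L(z_0)$ to each factor, use \eqref{E:2D}, and multiply. All the quantities have modulus one, so the mean over $z\in[N]^2$ of
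\[
\Big|f(R(Qz+z_0))-f(R(z_0))\Big(\frac{R(z)}{R(z_0)}\Big)^{it}\big(Q^{it}\gamma_{K,BN}\big)^{\deg R}\Big|
\]
tends to $0$ in the sense of $\lim_K\limsup_N\max_Q$. With $t=0$ and $\gamma_{K,BN}=1$ this is \eqref{E:conc}. In the last case the subtracted term is $R(z)^{it}$, which is within $|t|\delta$ of $1$ on $\Gamma_\delta$. As $\Gamma_\delta$ has positive density, \eqref{E:cone} follows.
\end{proof}

Theorem~\ref{T:dec}(iii) is the case $R(m,n)=m$, $z_0=(b,1)$ of \eqref{E:conc}.

\section{The inverse theorem and mixed seminorms}\label{S:inverse}

For $g\colon\Z\to\U$ supported on $[N]$ we abbreviate $U_s(g)=U_s(g;N)$ and put $\widehat g(\xi)=N^{-1}\sum_ng(n)e(n\xi)$. From the definition,
\begin{equation}\label{E:U}
U_{s+1}(g)=N^{-s-2}\sum_{h\in\Z^s}\Big|\sum_n\Delta_hg(n)\Big|^2=\frac1N\sum_{k\in\Z}U_s(\Delta_kg).
\end{equation}
In particular $0\le U_s(g)\le1$ for $s\ge1$.

\subsection{Two applications of the Cauchy--Schwarz inequality}
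The lemmas of this subsection involve no multiplicative structure.

\begin{lemma}\label{L:local}
Let $d,M\in\N$ with $dM\le N$. Let $v$ be the difference of two independent uniform elements of $[M]^s$. Then
\[
U_{s+2}(g)\le2^s\,\E_v\max_\xi|\widehat{\Delta_{dv}g}(\xi)|.
\]
\end{lemma}

\begin{proof}
If $G$ is supported on $[N]$, then
\[
\Big|\sum_nG(n)\Big|^2=\Big|\sum_n\E_{k\in[M]}G(n+dk)\Big|^2\le2N\,\E_{k,k'\in[M]}\sum_n\Delta_{d(k'-k)}G(n).
\]
Take $G=\Delta_hg$ and sum over $h\in\Z^j$ to get $U_{j+1}(g)\le2\,\E_{k,k'}U_j(\Delta_{d(k'-k)}g)$. After $s$ such steps we reach $U_2$. Parseval's identity gives $U_2(G)=N\int_0^1|\widehat G|^4\le\max|\widehat G|$ for $|G|\le 1$.
\end{proof}

\begin{lemma}\label{L:cube}
Let $\ell,B\in\N$, $\delta>0$ and $\kappa=2^{-\ell-2}$, and let $H\in\N$ be large in terms of $\ell,B,\delta$. Let $S\subset(H,2H]$ be a set of at least $\delta H^{1-\kappa}$ integers. Suppose that $g_j\colon\Z\to\U$, integers $|w_j|\le BN/H$, and reals $\alpha_t$ satisfy
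\[
\Big|\sum_{n\in[N]}e(n\alpha_t)\prod_{j=1}^\ell g_j(n+tw_j)\Big|\ge\delta N\qquad(t\in S).
\]
Then there are $t\in\Z$ and $r\in(\Z\setminus\{0\})^\ell$ such that $t+\omega\cdot r\in S$ for all $\omega\in\{0,1\}^\ell$ and
\[
\Big\|\sum_\omega(-1)^{|\omega|}\alpha_{t+\omega\cdot r}\Big\|_\T\le\frac HN.
\]
\end{lemma}

\begin{proof}
Put $W(n,t)=\one_{[N]}(n)\one_S(t)\,\epsilon_t\,e(n\alpha_t)$, with the phases $\epsilon_t$ chosen so that
\[
\sum_{(n,t)\in\Z^2}W(n,t)\prod_jg_j(n+tw_j)\ge\delta^2NH^{1-\kappa}.
\]
The $j$-th factor of the product is invariant under translation by $\tau_j=(-w_j,1)$. Replace $y=(n,t)$ by $y+k\cdot\tau$, where $k\cdot\tau=\sum_jk_j\tau_j$, and average over $k\in[H]^\ell$. Only $O_{\ell,B}(NH)$ points $y$ contribute. Applying \eqref{E:box} for each $y$, and then H\"older's inequality, we obtain
\[
\frac1{NH}\,\E_{k^0,k^1\in[H]^\ell}\sum_{y\in\Z^2}\prod_\omega\CC^{|\omega|}W(y+k^\omega\cdot\tau)\gg_{\ell,B,\delta}H^{-1/4}.
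\]
The pairs for which $r=k^1-k^0$ has a zero coordinate contribute at most $\ell/H$ to the left side. So for large $H$ there is a pair, with all $r_j\ne0$, for which the sum over $y$ has modulus at least $NH^{1/2}$. Translate $y$ by $-k^0\cdot\tau$. At most $H$ values of $t$ contribute, so for one of them
\[
\Big|\sum_n\prod_\omega\CC^{|\omega|}W\Big(n-\sum_j\omega_jr_jw_j,\ t+\omega\cdot r\Big)\Big|\ge NH^{-1/2}.
\]
In particular every $t+\omega\cdot r$ lies in $S$. The left side equals $|\sum_{n\in I}e(n\beta)|$, where $I$ is an interval and $\beta=\sum_\omega(-1)^{|\omega|}\alpha_{t+\omega\cdot r}$. It is therefore at most $1/(2\|\beta\|_\T)$, and the lemma follows.
\end{proof}

\subsection{Frequencies of derivatives}
Call $\xi$ \emph{$C$-major} if $\|q\xi\|_\T\le C/N$ for some $q\in[C]$. The next proposition is the heart of the paper.

\begin{proposition}\label{P:major}
Let $\rho(P)=\infty$, $s\ge0$ and $0<\delta<1$. There are $C,D\in\N$ such that the following holds for all large $N$. Let $a$ be $P$-structured, $g=a\one_{[N]}$, and $v\in\Z^s$ with all $|v_i|\le N/D$. Suppose that
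\[
|\widehat{\Delta_{dv}g}(\xi_d)|\ge\delta\qquad(d\in\CD),
\]
where $\CD$ contains at least a proportion $\delta$ of the divisors of $D$. Then $\xi_d$ is $C$-major for some $d\in\CD$. The threshold for $N$ depends only on $P,s,\delta$.
\end{proposition}

\begin{proof}
Let $\ell=2^s$ and $\kappa=2^{-\ell-2}$. Let $D$ be the product of a finite set $\CP\subset P$, where $\rho=\rho(\CP)$ is sufficiently large in terms of $s$ and $\delta$.

\smallskip
\textbf{Step 1} (Many prime dilates of one vector). Call a pair $(d,p)$ \emph{good} if $d\in\CD$, $p\mid d$, and
\begin{equation}\label{E:good}
\Big|\sum_m\Delta_{dv}g(pm)\,e(pm\xi_d)\Big|\ge\frac{\delta N}{2p}.
\end{equation}
For fixed $d\in\CD$, inequality \eqref{E:TK} shows that the primes $p\in\CP$ violating \eqref{E:good} have reciprocal sum at most $8/\delta^2$. For a uniformly random divisor $d$ of $D$, the sum $\sum_{p\mid d}1/p$ has mean $\rho/2$ and variance at most $1$. Hence
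\[
\E_{d\mid D}\sum_{p\colon(d,p)\text{ good}}\frac1p\ge\frac{\delta\rho}2-1-\frac8{\delta^2}.
\]
Reindex the good pairs by $(d/p,p)$. We find one divisor $d_0$ of $D$ for which the set $S_0=\{p\colon(pd_0,p)\text{ is good}\}$ has $\rho(S_0)\ge\delta\rho/2-1-8/\delta^2$. The sum of $H^{-\kappa}$ over the powers of two converges. So, if $\rho$ is large enough, there is a power of two $H$, exceeding any prescribed function of $s$ and $\delta$, such that
\[
S_1=S_0\cap(H,2H]\quad\text{satisfies}\quad|S_1|\ge H^{1-\kappa}.
\]
Note that $H\le D$. Put $w=d_0v$ and $\alpha_p=\xi_{pd_0}$. Since $pd_0\mid D$ for $p\in S_1$, we have $|w_i|\le N/H$.

\smallskip
\textbf{Step 2} (The product $p\alpha_p$ is nearly constant). Let $b$ be the sequence in the definition of $P$-structure, extended by zero to $\Z$, and let $Y=N/H$. For $p\in S_1$, the function $m\mapsto\Delta_{pw}g(pm)$ equals a constant in $\U$ times
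\[
\Delta_wb(m)\,\one_{1\le m\le Y_p},\qquad Y_p=N/p-\max_\omega\,\omega\cdot w\le Y.
\]
Thus \eqref{E:good} gives
\[
\Big|\sum_{1\le m\le Y_p}\Delta_wb(m)\,e(mp\alpha_p)\Big|\ge\frac{\delta Y}4.
\]
Round $Y_p$ down to a multiple of $\lfloor\delta Y/16\rfloor$, and round $p\alpha_p$ to the nearest multiple of $1/Y'$, where $Y'=\lceil100Y/\delta\rceil$. The sum still has modulus at least $\delta Y/8$. There are $O(\delta^{-1})$ rounded lengths. For each of them, Parseval's identity on $\Z/Y'\Z$ allows at most $64Y'/(\delta^2Y)=O(\delta^{-3})$ rounded frequencies modulo $1$. Hence there are $\theta\in\R$ and $S\subset S_1$, with $|S|\gg\delta^4H^{1-\kappa}$, such that
\begin{equation}\label{E:theta}
\|p\alpha_p-\theta\|_\T\le H/N\qquad(p\in S).
\end{equation}

\smallskip
\textbf{Step 3} (A cube of primes). For $p\in S$, the function $\Delta_{pw}g(n)$ is the product of the $\ell$ functions $\CC^{|\nu|}g(n+p\,\nu\cdot w)$, $\nu\in\{0,1\}^s$. It is supported on $[N]$, and $|\widehat{\Delta_{pw}g}(\alpha_p)|\ge\delta$. We apply Lemma~\ref{L:cube} with $B=s+1$ and with a small multiple of $\delta^4$ in place of $\delta$. It gives primes $p_\omega=t+\omega\cdot r\in S$, $\omega\in\{0,1\}^\ell$, with all $r_j\ne0$ and
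\begin{equation}\label{E:cube}
\Big\|\sum_\omega(-1)^{|\omega|}\alpha_{p_\omega}\Big\|_\T\le H/N.
\end{equation}
Let $J=\prod_\omega p_\omega$. Multiply \eqref{E:cube} by $J$, write $J\alpha_{p_\omega}=(J/p_\omega)\,p_\omega\alpha_{p_\omega}$, and use \eqref{E:theta}. This gives
\[
\|q\theta\|_\T\ll_{s,D}\frac1N,\qquad\text{where }q=\sum_\omega(-1)^{|\omega|}\frac J{p_\omega}\in\Z.
\]
Because all $r_j\neq0$, the largest of the primes $p_\omega$ occurs at exactly one vertex. It divides every term of $q$ except one, so $q\ne0$. Also $|q|\ll_{s,D}1$. By \eqref{E:theta}, $\|qp\alpha_p\|_\T\ll_{s,D}1/N$ for every $p\in S$. So $\alpha_p=\xi_{pd_0}$ is $C$-major for some $C=C(s,D)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:inv}}
Let $g=a\one_{[N]}$ with $N$ large, and suppose that $U_{s+2}(g)\ge2^{s+2}\delta$ for some $s\ge0$ and $\delta>0$. Implied constants may depend on $P,s,\delta$. Take $C,D$ from Proposition~\ref{P:major}, and apply Lemma~\ref{L:local} with $M=\lfloor N/D\rfloor$ to every $d\mid D$. This gives
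\[
\E_v\,\E_{d\mid D}\max_\xi|\widehat{\Delta_{dv}g}(\xi)|\ge4\delta.
\]
So with probability at least $\delta$ the vector $v$ satisfies the hypothesis of Proposition~\ref{P:major}. For each such $v$ there are $d\mid D$ and a $C$-major $\xi\in[0,1)$ with $|\widehat{\Delta_{dv}g}(\xi)|\ge\delta$.

Suppose first that $s\ge1$. Rounding $\xi$ to the nearest multiple of $\delta/(10N)$ changes the Fourier coefficient by less than $\delta/2$, and leaves $O(1)$ possible pairs $(d,\xi)$. Each value of $v$ has probability at most $M^{-s}$. Hence a single $\xi$ satisfies $|\widehat{\Delta_hg}(\xi)|\ge\delta/2$ for $\gg N^s$ vectors $h$. Expanding the square, and using \eqref{E:U} and $U_s\ge0$, we get
\[
1\ll N^{-s}\sum_{h\in\Z^s}|\widehat{\Delta_hg}(\xi)|^2=\frac1N\sum_{k\in\Z}e(-k\xi)\,U_s(\Delta_kg)\le U_{s+1}(g).
\]
We have lowered the degree, and by iterating we reduce to the case $s=0$.

In that case we have found a $C$-major $\xi$ with $|\widehat g(\xi)|\ge\delta$. Let $q$ be a multiple of $C!$ larger than $4\pi C/\delta$. Partition $[N]$ into the $q^2$ sets
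\[
\{(i-1)N/q<n\le iN/q\colon n\equiv r\ (\mathrm{mod}\ q)\},\qquad i,r\in[q].
\]
On each of them $e(n\xi)$ varies by at most $\delta/2$. So the sum of $a$ over one of them has modulus at least $\delta N/(2q^2)$. This sum is a difference of two sums of the kind in the statement, and the theorem follows. \qed

\begin{corollary}\label{C:unif}
Let $s\ge2$. If $f\in\CM_a$, then $U_s(f;N)\to0$. If the action is finitely generated, $F\in X_a$, $|F|\le1$, and $a_x(n)=F(T_nx)$, then $\int U_s(a_x;N)\,d\mu(x)\to0$.
\end{corollary}

\begin{proof}
The first claim is immediate from Theorem~\ref{T:inv}. For the second, choose $P$ with $\rho(P)=\infty$ on which $T_p$ is constant. Then $a_x$ is $P$-structured for almost every $x$. For $\delta>0$ and $N\ge N_0$, Theorem~\ref{T:inv} gives
\[
U_s(a_x;N)\le\delta+\frac1{\eta N}\sum_{i,r\in[q]}\Big|\sum_{n\le iN/q,\ n\equiv r\,(\mathrm{mod}\ q)}F(T_nx)\Big|.
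\]
Integrate and use Proposition~\ref{P:factor}.
\end{proof}

\subsection{Vanishing properties}\label{SS:vanish}
We need a standard generalized von Neumann inequality (compare \cite[Appendix~C]{GT10}), in a form that allows convex cutoffs and congruence conditions.

\begin{lemma}\label{L:gvn}
Let $r\ge2$ and $\ell,q\in\N$. Let $L_0,\dots,L_\ell$ be non-zero linear forms on $\Z^r$, with integer coefficients of any sign, such that $L_0$ is independent of each of the others. Let $B$ be the sum of the absolute values of the coefficients of $L_0$. For every $\eps>0$ there is $C$ such that, for all large $N$,
\[
\Big|N^{-r}\sum_{z\in\Omega\cap\Z^r}w(z)\prod_{j=0}^\ell a_j(L_j(z))\Big|\le\eps+C\,U_{\ell+1}(a_0;BN)^{2^{-\ell-1}}.
\]
This holds uniformly for convex $\Omega\subset[-N,N]^r$, for $w\colon\Z^r\to\U$ invariant under $q\Z^r$, and for $a_j\colon\Z\to\U$ with $a_0$ supported on $\N$.
\end{lemma}

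\begin{proof}
We may replace $a_0$ by $g=a_0\one_{[BN]}$. Choose $\tau_j\in q\Z^r$ with $L_j(\tau_j)=0$ and $c_j=L_0(\tau_j)\ne0$. Let $H=\lceil\eps'N\rceil$, with $\eps'$ small. In the product, replace $z$ by $z+k\cdot\tau$ and average over $k\in[H]^\ell$. By convexity this changes the normalized sum by $O(H/N)\le\eps$. By \eqref{E:box}, the average over $k$ has modulus at most $\beta(L_0(z))^{2^{-\ell}}$, where
\[
\beta(n)=\E_{k^0,k^1\in[H]^\ell}\prod_\omega\CC^{|\omega|}g\Big(n+\sum_jc_jk_j^{\omega_j}\Big)\ge0.
\]
The form $L_0$ takes each value $O(N^{r-1})$ times on $[-N,N]^r$. So by H\"older's inequality, the $2^\ell$-th power of the modulus of the new normalized sum is
\[
\ll\frac1N\sum_n\beta(n)\le\frac1{NH^\ell}\sum_{h\in\Z^\ell}\Big|\sum_n\Delta_hg(n)\Big|\ll\Big(\frac NH\Big)^\ell U_{\ell+1}(a_0;BN)^{1/2}.
\]
The last step uses the Cauchy--Schwarz inequality and \eqref{E:U}.
\end{proof}

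When applying this lemma we extend sequences on $\N$ by zero. If only one form is present, we add a second one with $a_1=1$.

\begin{proposition}\label{P:vanish}
For any action, any $F\in X_a$, any primitive rational polynomial $R$ and any regions $\Omega_N$, we have $N^{-2}\sum_{z\in\Omega_N}T_{R(z)}F\to0$ in $L^2(\mu)$.
\end{proposition}

\begin{proof}
Write $R=c\prod_jL_j^{k_j}$ and let $f\in\CM_a$. Since $\CM_p$ is a group and $\gcd_jk_j=1$, some $f^{k_j}$ is aperiodic. Lemma~\ref{L:gvn} and Corollary~\ref{C:unif} give $N^{-2}\sum_{z\in\Omega_N}f(R(z))\to0$. We conclude by spectral transfer.
\end{proof}

This contains Theorem~\ref{T:dec}(ii). For part (iv), the integrand in the definition of $\nnorm{F_a}_{U^s}$ is an average over $[N]^{s+1}$ along the forms $n+\omega\cdot h$. The form $n$ is independent of the others, and the corresponding factor is $F_a(T_nx)$. So Lemma~\ref{L:gvn} and Corollary~\ref{C:unif} show that the integral tends to $0$. This completes the proof of Theorem~\ref{T:dec}.

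\section{Pairwise independent linear forms -- Proof of Theorem \ref{T:A}}\label{S:A}

A subscript $j$ on $\Pi$, $X_p$, $X_a$ or $\CI$ refers to the action $T_{j,n}$. By Proposition~\ref{P:factor}, each $\Pi_j$ is a conditional expectation, so it preserves bounds on functions.

\subsection{Characteristic factors}
Under the assumptions of Theorem~\ref{T:A}, for all regions $\Omega_N$,
\begin{equation}\label{E:charA}
N^{-2}\sum_{z\in\Omega_N}\Big(\prod_{j=1}^\ell T_{j,L_j(z)}F_j-\prod_{j=1}^\ell T_{j,L_j(z)}\Pi_jF_j\Big)\to0\quad\text{in }L^2(\mu).
\end{equation}
Indeed, the difference telescopes into $\ell$ products of bounded functions, and the $j$-th product contains $F_j-\Pi_jF_j\in X_{j,a}$. Apply Lemma~\ref{L:gvn} at almost every point $x$, integrate, and use Corollary~\ref{C:unif}. This gives convergence in $L^1(\mu)$, and hence in $L^2(\mu)$ because the averages are uniformly bounded.

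\subsection{The pretentious averages}
We state the next result for rational polynomials, so that it also serves in Section~\ref{S:B}. The average over $Q$ in part (ii) is the device from \cite{FKM} that is used in \cite{Fr}.

\begin{proposition}\label{P:pret}
Let $T_{1,n},\dots,T_{\ell,n}$ be finitely generated actions and $R_1,\dots,R_\ell$ rational polynomials.
\begin{enumerate}[(i)]
\item For bounded $F_j$ and any grid $\Lambda$, the averages $\E_{z\in[N]^2}\one_\Lambda(z)\prod_jT_{j,R_j(z)}\Pi_jF_j$ converge in $L^2(\mu)$.
\item Let $z_0\in\Z^2$. Suppose that each $R_j$ has value $1$ at $z_0$ and that its factors are positive there. As an alternative for $j=1$, we allow $R_1=L\widetilde R$, where $L(z_0)=0$ and the factors of $\widetilde R$ are positive at $z_0$. Then, for $F=\one_A$,
\[
\liminf_{K\to\infty}\liminf_{N\to\infty}\E_{Q\in\Phi_K}\E_{z\in[N]^2}\int F\prod_{j=1}^\ell T_{j,R_j(Qz+z_0)}\Pi_jF\,d\mu\ge\mu(A)^{\ell+1}.
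\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{E:per}, the summand in (i) is arbitrarily close, in mean, to a periodic function of $z$. Averages of periodic functions converge, so the averages in (i) form a Cauchy sequence.

In (ii), suppose first that every $R_j(z_0)=1$. By \eqref{E:conc} the limit equals $\int F\prod_j\Pi_jF\,d\mu$, and \eqref{E:chu} applies. In the alternative case,
\[
R_1(Qz+z_0)=Q\,L(z)\,\widetilde R(Qz+z_0).
\]
We use \eqref{E:conc} for $R_2,\dots,R_\ell$ and for $\widetilde R$, noting that $T_{1,QL(z)}$ is an isometry. This replaces the product over $j$ by
\[
T_{1,QL(z)\widetilde R(z_0)}\Pi_1F\cdot\prod_{j\ge2}\Pi_jF.
\]
By \eqref{E:met}, the average of the first factor over $Q$ tends in $L^2(\mu)$ to $\E(\Pi_1F|\CI_1)=\E(F|\CI_1)$, uniformly in $z$. Again \eqref{E:chu} applies.
\end{proof}

\subsection{Conclusion}
The convergence in Theorem~\ref{T:A}(i) follows from \eqref{E:charA} and Proposition~\ref{P:pret}(i). If the $j$-th action is aperiodic, then $F_j-\int F_j\,d\mu\in X_{j,a}$ by Proposition~\ref{P:factor}. So $\Pi_jF_j=\int F_j\,d\mu$, which identifies the limit.

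For part (ii), fix $K$ so large that the inner limit inferior in Proposition~\ref{P:pret}(ii) exceeds $\mu(A)^{\ell+1}-\eps/2$, and that $Qz+z_0\in\N^2$ for all $Q\in\Phi_K$ and $z\in\N^2$. For each $Q$ the sets $Q[N]^2+z_0$ are regions of side $O(N)$. So \eqref{E:charA} lets us replace every $\Pi_jF$ by $F$. The integrals are then the measures in the statement, and they lie in $[0,1]$. Hence, for every large $N$, there is $Q\in\Phi_K$ such that the required inequality holds at $\eps N^2/2$ or more points of $Q[N]^2+z_0$. These points lie in a square of side $O_{K,z_0}(N)$, so the lower density is positive. \qed

\section{Two rational polynomials -- Proof of Theorem \ref{T:B}}\label{S:B}

Write $R_1=c_1\prod_{j=1}^sL_j^{k_j}$ with pairwise independent forms, where $L_1,L_2$ are the forms in $R_2$ and $k_1,k_2$ may be zero. The assumption on $R_1$ says that $\gcd(k_3,\dots,k_s)=1$. The rational polynomial $R_2$ is primitive.

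\subsection{Characteristic factors}
The proof of the next result is a one-variable version of the Daboussi--K\'atai argument in \cite[Section~8]{Fr}.

\begin{proposition}\label{P:charB}
Let $T_{2,n}$ be finitely generated, let $|F_1|,|F_2|\le1$, and let $\Omega_N$ be regions. Suppose that either $F_1\in X_{1,a}$, or $T_{1,n}$ is finitely generated and $F_2\in X_{2,a}$. Then
\[
N^{-2}\sum_{z\in\Omega_N}T_{1,R_1(z)}F_1\cdot T_{2,R_2(z)}F_2\to0\quad\text{in }L^2(\mu).
\]
\end{proposition}

\begin{proof}
Suppose that $F_1\in X_{1,a}$. Use the coordinates $(u,v)=(L_1(z),L_2(z))$. Then $\Omega_N$ becomes the intersection of a convex subset of $[1,BN]^2$, for a fixed $B$, with a fixed coset of a finite index subgroup of $\Z^2$. Let $w_N$ be its indicator. For $j\ge3$ we have $L_j=\alpha_ju+\beta_jv$ with non-zero rationals $\alpha_j,\beta_j$. Put $G(u,v)=T_{1,R_1(u,v)}F_1$ when $w_N(u,v)=1$, and $G(u,v)=0$ otherwise.

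Choose a finite set $\CP$ of primes on which $T_{2,p}$ is constant, with $\rho=\rho(\CP)$ arbitrarily large. By discarding small primes we ensure that no quotient of distinct elements of $\CP$ equals one of the numbers $\alpha_i\beta_j/(\alpha_j\beta_i)$. Then the forms
\begin{equation}\label{E:forms}
u,\qquad v,\qquad\alpha_jpu+\beta_jv\quad(j\ge3,\ p\in\CP)
\end{equation}
are pairwise independent. The function $G'(u,v)=T_{2,c(pu)^kv^l}F_2$ does not depend on $p\in\CP$. Apply \eqref{E:TK} in the variable $u$, for each $v$ and $x$. With the Cauchy--Schwarz inequality it shows that our normalized sum equals
\[
\frac1{\rho N^2}\sum_{u,v\in[BN]}G'(u,v)\sum_{p\in\CP}G(pu,v)+O(\rho^{-1/2}).
\]
The squared $L^2(\mu)$ norm of the main term is
\[
\ll\frac1{\rho^2N^2}\sum_{p,p'\in\CP}\sum_{u,v}\langle G(pu,v),G(p'u,v)\rangle .
\]
The terms with $p=p'$ contribute $O(1/\rho)$. For $p\ne p'$, by \eqref{E:spec}, the sum over $u,v$ is the integral against $\sigma_{F_1}$ of
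\[
\sum_{u,v}w_N(pu,v)\,w_N(p'u,v)\,f(R_1(pu,v))\,\overline{f(R_1(p'u,v))}.
\]
The weight here is the indicator of a convex set times a fixed periodic function. If $f$ is aperiodic, then so is $f^{k_j}$ for some $j\ge3$. This function is evaluated at $\alpha_jpu+\beta_jv$, which by \eqref{E:forms} is independent of all the other forms that occur. Clearing denominators in the forms changes the sum only by a constant of modulus one. So Lemma~\ref{L:gvn} and Corollary~\ref{C:unif} show that the sum is $o(N^2)$. By bounded convergence the same holds for its integral. Let $N\to\infty$ and then $\rho\to\infty$.

In the second case we may assume, by the first, that $F_1\in X_{1,p}$. By \eqref{E:per} we can replace $T_{1,R_1(z)}F_1$ by $T_{1,R_1(z^{(K)})}F_1$, with an error that tends to $0$ as $K\to\infty$. The new factor is constant on each residue class modulo $Q_K$. On each class we apply Proposition~\ref{P:vanish} to $R_2$ and $F_2$.
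\end{proof}

\subsection{Proof of parts (i) and (ii)}
Proposition~\ref{P:charB} gives \eqref{E:charA} with $R_1,R_2$ in place of the linear forms. Since $z_0\in\Z_+^2$, every factor that does not vanish at $z_0$ is positive there. So Proposition~\ref{P:pret} applies, and we conclude exactly as at the end of Section~\ref{S:A}. \qed

\subsection{Proof of part (iii)}
The function $R_1$ is homogeneous of degree $0$, is continuous near $z_0\in\Z_+^2$, and equals $1$ there. So cones $\Gamma_\delta$ as in Proposition~\ref{P:conc} exist for $R_1$. Let $F=\one_A$ and consider
\[
I=\E_{z\in\Gamma_\delta\cap[N]^2}\int F\cdot T_{1,R_1(Q_Kz+z_0)}F\cdot T_{2,R_2(Q_Kz+z_0)}F\,d\mu .
\]
For fixed $\delta$ and $K$, the points $Q_Kz+z_0$ form regions of side $O(N)$ with $\gg N^2$ elements. We let $N\to\infty$, then $K\to\infty$, then $\delta\to0^+$, and make two replacements with vanishing error.

By the first case of Proposition~\ref{P:charB} and by \eqref{E:cone}, the second factor can be replaced by $\Pi_1F$. Then, by Proposition~\ref{P:vanish} and \eqref{E:conc}, the third factor can be replaced by $\Pi_2F$. We are left with $\int F\cdot\Pi_1F\cdot\Pi_2F\,d\mu$, which is at least $\mu(A)^3$ by \eqref{E:chu}.

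Hence there are $\delta$ and $K$ such that $I\ge\mu(A)^3-\eps/2$ for all large $N$. The required inequality then holds at $Q_Kz+z_0$ for at least a proportion $\eps/2$ of the points $z\in\Gamma_\delta\cap[N]^2$. This gives positive lower density. \qed

\end{document}
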